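\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title[Optimal exponents for rational homotopy invariants]{Optimal exponents in fractional Sobolev estimates for rational homotopy invariants}
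\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\n$ be a smooth simply connected compact manifold without boundary and let $\deg:\pi_N(\n)\to\R$ be a nonzero homomorphism. We prove that for every $\beta\in(0,1]$,
\[
|\deg(f)|\le C\,[f]_{W^{\beta,\frac N\beta}(\Sp^N)}^{\frac{N+L(\deg)}{\beta}},
\]
which answers a question of Park and Schikorra. The integer $L(\deg)$ is read off from the Halperin--Stasheff model of $\n$. We show that the exponent is optimal for every $\n$, every $\deg$ and every $\beta$. The construction behind the optimality also determines Gromov's Lipschitz distortion in $\pi_N(\n)$ up to a subpolynomial factor, whether or not $\n$ is formal. An example shows that such a factor cannot be avoided for Sobolev energies either.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $N\ge2$ and $\n\subset\R^M$ is a smooth compact connected manifold without boundary. It is simply connected unless we say otherwise. A \emph{rational homotopy invariant} is a homomorphism
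\[
\deg:\pi_N(\n)\to\R,
\]
and we write $\deg(f)$ for its value on the class of a map $f:\Sp^N\to\n$. The Brouwer degree and the Hopf degree are the basic examples.

Gromov \cite{Gromov99} asked how large $\deg(f)$ can be in terms of the Lipschitz constant of $f$. We consider this problem for the critical Sobolev seminorms
\[
[f]_{W^{\beta,\frac N\beta}}:=\left(\int_{\Sp^N}\int_{\Sp^N}\frac{|f(x)-f(y)|^{N/\beta}}{|x-y|^{2N}}\,dx\,dy\right)^{\frac\beta N},\quad 0<\beta<1,
\]
with $[f]_{W^{1,N}}:=\|Df\|_{L^N}$, and for the weaker gap potentials
\[
\G_\eps(f):=\iint_{|f(x)-f(y)|>\eps}\frac{dx\,dy}{|x-y|^{2N}}.
\]

The Brouwer degree is estimated in all these norms by Bourgain--Brezis--Mironescu \cite{BBM05}, and by gap potentials by Bourgain--Brezis--Nguyen \cite{BBN05}. For $\beta=1$, Rivi\`ere \cite{R98} treated the Hopf degree, and Hardt--Rivi\`ere \cite{HR08} estimated every $\deg$ by means of tree-graph integrals. Van Schaftingen \cite{VS20} showed that a bound on $\G_\eps(f)$ confines $f$ to finitely many homotopy classes, with a doubly exponential count, and asked about the Hopf degree. Schikorra--Van Schaftingen \cite{SVS20} then proved the sharp power estimate for the Hopf degree when $\beta$ is above a threshold. Park--Schikorra \cite{PS22} extended this to every $\deg$: they obtained the exponent $(N+L)/\beta$, with $L$ the number of arrows in the tree-graphs, for $\beta>\beta_0(\deg)$. They asked whether one can take $\beta_0=0$.

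A second problem, raised in \cite[Section 2.5.2]{HR08}, is to find the optimal exponent. It was found for particular targets in \cite{R98,HR08,SVS20}, and most recently by Detaille--Grzela--Mazowiecka \cite{DGM25}, who construct efficient maps into $\Sp^{2n}$ and $\mathbb{CP}^n$. For the Lipschitz constant this is Gromov's distortion problem. Berdnikov--Manin \cite{BM22} solved it for scalable targets and disproved Gromov's conjectured answer in general. The self-maps of Berdnikov--Guth--Manin \cite{BGM24} give the exponent for formal targets. For non-formal targets, where such self-maps do not exist, Elliott \cite{E20} gave upper bounds by iterated integrals, and we know of no general matching construction.

Our main result settles both problems.

\begin{theorem}\label{th:main}
Let $\deg:\pi_N(\n)\to\R$ be a nonzero homomorphism, and let $L=L(\deg)\in\{0,\dots,N-2\}$ be the integer defined in \eqref{eq:L} below.
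\begin{enumerate}
\item[(i)] For every $\beta\in(0,1]$ there is $C=C(\deg,\beta)$ such that for all $f\in\Lip(\Sp^N,\n)$,
\begin{equation}\label{eq:main}
|\deg(f)|\le C\,[f]_{W^{\beta,\frac N\beta}}^{\frac{N+L}\beta}.
\end{equation}
Moreover, $|\deg(f)|\le C\,\G_\eps(f)^{\frac{N+L}N}$ for all continuous $f$ and all $0<\eps\le\eps_0(\n)$.
\item[(ii)] For every large $\lambda$ there is $f_\lambda\in C^\infty(\Sp^N,\n)$ with
\[
|\deg(f_\lambda)|\ge c\,\lambda^{N+L}\quad\text{and}\quad\Lip(f_\lambda)\le\lambda\,e^{C(\log\log\lambda)^2}.
\]
Consequently, none of the exponents in \textup{(i)} can be lowered.
\end{enumerate}
\end{theorem}

By (ii), $L(\deg)$ is at most the number $L$ in \cite{PS22}. Since nontrivial classes have energy bounded away from zero, (i) answers the question of Park and Schikorra affirmatively. By density, \eqref{eq:main} extends to all maps in $W^{\beta,N/\beta}(\Sp^N,\n)$, whose homotopy classes are defined in \cite{BN95}. The factor $e^{C(\log\log\lambda)^2}$ cannot be replaced by a constant in general, even if the Lipschitz constant is replaced by a Sobolev energy; see Proposition~\ref{pr:loss}.

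To define $L$ we recall the \emph{filtered model} of Halperin--Stasheff \cite[Sections 3 and 4]{HS79}. It is a free graded-commutative algebra $\Lambda Z$ on a space $Z=\bigoplus Z^n_k$. Here $n$ is the degree and $k$ is the \emph{lower degree}; both are additive under products. Each $Z^n$ has finite dimension, and $Z_k^n=0$ unless $0\le k\le n-2$. The algebra carries two differentials $D_0$ and $D$, with the following properties.
\begin{itemize}
\item $(\Lambda Z,D_0)$ is the minimal model of the algebra $H^*(\n;\R)$ with zero differential. It is defined over $\mathbb Q$, the differential $D_0$ lowers $k$ by exactly one, and the cohomology lies in lower degree $0$.
\item $D-D_0$ lowers $k$ by at least two, and there is a quasi-isomorphism $\mu:(\Lambda Z,D)\to\Omega(\n)$ to the de Rham algebra.
\end{itemize}
Let $D':Z\to Z$ be the linear part of $D$. Sullivan's theory \cite{S77,FHT01} identifies $\Hom(\pi_N(\n),\R)$ with $H^N(Z,D')$. We set
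\begin{equation}\label{eq:L}
L(\deg):=\min\{k:\ \deg\text{ is represented by a $D'$-cocycle in }Z^N_0\oplus\dots\oplus Z^N_k\}.
\end{equation}
In particular, $L(\deg)=0$ if and only if $\deg(f)=\int f^*\omega$ for a closed form $\omega$, that is, if and only if $\deg$ factors through the Hurewicz map.

Fix a basis $\deg_1,\dots,\deg_r$ of $\Hom(\pi_N(\n),\R)$, with $L_i:=L(\deg_i)$, such that for each $k$ the elements with $L_i\le k$ span $\{\deg:L(\deg)\le k\}$. For $\alpha\in\pi_N(\n)$ put
\[
\|\alpha\|:=\max\Big\{16,\ \max_i|\deg_i(\alpha)|^{\frac1{N+L_i}}\Big\}.
\]
Let $\E_\beta(\alpha)$ and $\Lip(\alpha)$ be the infima of $[g]_{W^{\beta,N/\beta}}^{N/\beta}$ and of $\Lip(g)$ over the Lipschitz maps $g$ in $\alpha$. We write $\E_\beta(f)$ for the same infimum over the free homotopy class of $f$.

Theorem~\ref{th:main} rests on three propositions. The first says that on homotopy classes all critical energies are equivalent.

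\begin{proposition}\label{pr:compare}
Let $\n$ be not necessarily simply connected. There are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ and $f\in C^0(\Sp^N,\n)$,
\[
\E_1(f)\le C\,\G_\eps(f),
\]
and $f$ is null-homotopic if $C\G_\eps(f)<1$. Moreover, $C_\beta^{-1}\E_1(f)\le\E_\beta(f)\le C_\beta\,\E_1(f)$ for every $\beta\in(0,1)$.
\end{proposition}

The second is the Hardt--Rivi\`ere estimate, with the filtered model in place of the minimal model.

\begin{proposition}\label{pr:upper}
For $g\in C^\infty(\Sp^N,\n)$ we have $|\deg(g)|\le C(1+\|Dg\|_{L^N})^{N+L(\deg)}$.
\end{proposition}

The third shows that the invariants $\deg_i$ are nearly the only obstructions to finding small representatives.

\begin{proposition}\label{pr:lower}
For every $\alpha\in\pi_N(\n)$ we have $\Lip(\alpha)\le\|\alpha\|\,e^{C(\log\log\|\alpha\|)^2}$.
\end{proposition}

Together they give the size of every homotopy class.

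\begin{corollary}\label{co:size}
For $\beta\in(0,1]$ and $\alpha\ne0$,
\[
c\,\|\alpha\|^N\le\E_\beta(\alpha)\le C\Lip(\alpha)^N\le\|\alpha\|^Ne^{C'(\log\log\|\alpha\|)^2}.
\]
Hence, as $\lambda\to\infty$, the number of classes with $\E_\beta(\alpha)\le\lambda^N$, or with $\Lip(\alpha)\le\lambda$, is $\lambda^{\sum_i(N+L_i)+o(1)}$. If $\alpha$ has infinite order, its distortion is
\[
\max\{n:\Lip(n\alpha)\le\lambda\}=\lambda^{N+L(\alpha)+o(1)},\qquad L(\alpha):=\min\{L(\deg):\deg(\alpha)\ne0\}.
\]
\end{corollary}

Gromov conjectured that the distortion is comparable to an integer power of $\lambda$, and that this power exceeds $N$ exactly when the rational Hurewicz image of $\alpha$ vanishes; see \cite[Section 1.1]{BM22}. Although this is false as stated \cite[Theorem C]{BM22}, it is thus true up to $o(1)$ in the exponent. We do not determine the exact subpolynomial factor. For formal targets it is at most a power of a logarithm, which suggests the following.

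\begin{question}
Can the factor in Proposition~\ref{pr:lower} always be replaced by $(\log\|\alpha\|)^C$?
\end{question}

The three propositions are proved in Sections~\ref{s:compare}, \ref{s:upper} and \ref{s:lower}. In Section~\ref{s:main} we deduce Theorem~\ref{th:main} and Corollary~\ref{co:size}, and Section~\ref{s:examples} contains examples. Constants may depend on $N$, on $\n$, on the fixed algebraic choices and, where they appear, on $\beta$ and $\deg$.

\section{Hyperbolic Geometry Estimates: Proof of Proposition~\ref{pr:compare}}\label{s:compare}

In this section $\n$ need not be simply connected. As in \cite{BBM05,BBN05,VS20}, we extend $f$ to the ball by averaging and count the places where the extension is far from $\n$. The new step is Lemma~\ref{la:linear}, which turns this count into a linear bound for the energy.

Let $\B\subset\R^{N+1}$ be the open unit ball, and let $d_h$ be the distance of the hyperbolic metric $2|dX|/(1-|X|^2)$. Fix $\delta>0$ such that the nearest point projection $\Pi$ onto $\n$ is smooth near $\mathcal O:=\{\dist(\cdot,\n)\le\delta\}$. We call a pair $(F,P)$ \emph{$\ell$-admissible} if
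\begin{itemize}
\item $F:\overline\B\to\R^M$ is continuous, and $\ell$-Lipschitz on $(\B,d_h)$;
\item $P\subset\B$ is finite, and $F(X)\in\mathcal O$ whenever $d_h(X,P)\ge1$.
\end{itemize}
Its \emph{boundary map} is $\Pi\circ F|_{\Sp^N}$.

\begin{lemma}\label{la:extension}
There is $\ell=\ell(N,\n)$ such that for $\eps\le\delta/4$ every $f\in C^0(\Sp^N,\n)$ is the boundary map of an $\ell$-admissible pair with $\#P\le C\G_\eps(f)$.
\end{lemma}

\begin{proof}
For $X\in\B$ and $y\in\Sp^N$ set $h=1-|X|$ and $\kappa(X,y)=(2h-|X-y|)_+$. Then $\kappa\le h$, $\int\kappa\,dy\ge ch^{N+1}$, and $\kappa$ is $3$-Lipschitz in $X$. Hence
\[
F(X):=\frac{\int\kappa(X,y)f(y)\,dy}{\int\kappa(X,y)\,dy}
\]
satisfies $|DF|\le C/h$, so it is $\ell$-Lipschitz for $d_h$. It extends continuously by $f$.

Let $\Gamma=\{(y,y'):|f(y)-f(y')|>\eps\}$. Averaging the inequality $\dist(F(X),\n)\le|F(X)-f(y')|$ over $y'$, we find
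\[
\dist(F(X),\n)\le\eps+Cv(X),\qquad v(X):=h^{-2N}\big|\Gamma\cap B(X,2h)^2\big|.
\]
A pair $(y,y')$ contributes to $v(X)$ only if $h\ge|y-y'|/4$ and $|X-y|<2h$. By Fubini's theorem,
\[
\int_\B v(X)\frac{dX}{h^{N+1}}\le C\iint_\Gamma\int_{|y-y'|/4}^1\frac{dh}{h^{2N+1}}\,dy\,dy'\le C\G_\eps(f).
\]
So $\{\dist(F,\n)\ge\delta/2\}$ has hyperbolic volume at most $C\G_\eps(f)$. Let $P$ be a maximal $1$-separated subset of the compact set $\{\dist(F,\n)\ge\delta\}$. The hyperbolic balls of radius $\min\{\frac12,\frac\delta{2\ell}\}$ around its points are disjoint and lie in the former set. This gives the bound on $\#P$.
\end{proof}

We say that a hyperbolic hyperplane \emph{splits} $P$ if it has distance at least $1$ from $P$ and there are points of $P$ on both sides.

For $x\in\Sp^N$ and $\tau\ge0$, consider the hyperplane orthogonal to the ray from $0$ to $x$ at distance $\tau$ from $0$. Let $U(x,\tau)$ be the closed half-space that it bounds on the side of $x$. The hyperplanes for $\tau$ and $\tau'$ are at distance $|\tau-\tau'|$. The Euclidean distance from $x$ to points of $\partial U(x,\tau)$ ranges between $2/(e^\tau+1)$ and $2/\sqrt{e^{2\tau}+1}$. Therefore
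\begin{equation}\label{eq:halfspace}
\B\cap B(x,e^{-\tau})\subset U(x,\tau)\subset B(x,2e^{-\tau}).
\end{equation}

\begin{lemma}\label{la:count}
Assume that $0\in P$ and that no hyperplane splits $P$. Let $r(x)$ be the Euclidean distance from $x\in\Sp^N$ to $P$. Then $\int_{\Sp^N}r(x)^{-N}dx\le C\,\#P$.
\end{lemma}

\begin{proof}
We use the farthest-point ordering familiar from computational geometry. Put $X_1=0$ and $d_1=1$. Let $X_i\in P$ be a point farthest from $\{X_1,\dots,X_{i-1}\}$ in the Euclidean metric, and let $d_i$ be that distance. The $d_i$ are nonincreasing.

Fix $x$ with $r:=r(x)\le\frac1{60}$, and let $X\in P$ satisfy $|X-x|=r$. We claim that some $Y\in P$ has $4r\le|Y-x|\le60r$. Otherwise, define $\tau\ge1$ by $e^{-\tau-1}=4r$. By \eqref{eq:halfspace} and $8e^2<60$, each point of $P$ lies in $U(x,\tau+1)$ or outside $U(x,\tau-1)$. The point $X$ is of the first kind and $0$ is of the second, so $\partial U(x,\tau)$ splits $P$. This proves the claim.

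Let $j$ be the last index with $d_j>r$. Every point of $P$ is within $r$ of $\{X_1,\dots,X_j\}$. Choose $a,b\le j$ with $|X_a-X|\le r$ and $|X_b-Y|\le r$. Since $|X-Y|\ge3r$, we have $a\ne b$. For $i=\max\{a,b\}$ we get
\[
r<d_i\le|X_a-X_b|\le63r,\qquad|x-X_i|\le61r<61d_i.
\]
Thus on all of $\Sp^N$,
\[
r(x)^{-N}\le60^N+\sum_i(63/d_i)^N\,\mathbf 1_{B(X_i,61d_i)}(x),
\]
and each term has bounded integral.
\end{proof}

\begin{lemma}\label{la:linear}
The boundary map $f$ of an $\ell$-admissible pair $(F,P)$ satisfies $\E_1(f)\le C_1\#P$, where $C_1=C_1(N,\n,\ell)$.
\end{lemma}

\begin{proof}
We argue by induction on $\#P$. If $P=\emptyset$, then $\Pi\circ F$ is a null-homotopy and $\E_1(f)=0$.

\underline{Case 1: no hyperplane splits $P$.} M\"obius transformations preserve admissibility and $\E_1$, so we may assume that $0\in P$. Let $2e^{-\tau}=r(x)$. By \eqref{eq:halfspace}, $P$ does not meet $U(x,\tau)$, while $(1-s)x\in U(x,\tau+1)$ for $0<s\le r(x)/6$. So these points have distance at least $1$ from $P$, and
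\[
g_t(x):=\Pi\circ F\big((1-t\,r(x)/6)\,x\big),\qquad0\le t\le1,
\]
is a homotopy starting at $f$. As $r$ is $1$-Lipschitz, $|Dg_1|\le C\ell/r$. Lemma~\ref{la:count} gives $\int|Dg_1|^N\le C_1\#P$. This fixes $C_1$.

\underline{Case 2: a hyperplane $\Sigma$ splits $P$.} Let $U_\pm$ be the closed half-spaces bounded by $\Sigma$, and $P_\pm=P\cap U_\pm$. The nearest point retraction $\pi_\pm$ of $(\B,d_h)$ onto $U_\pm$ is $1$-Lipschitz and maps $U_\mp$ to $\Sigma$. It extends continuously to $\overline\B$, and it maps the boundary cap of $U_\mp$ homeomorphically onto the closed disc $\overline\Sigma$. Since $d_h(\Sigma,P)\ge1$, the pairs $(F\circ\pi_\pm,P_\pm)$ are $\ell$-admissible, with the same $\ell$. Their boundary maps $f_\pm$ are the restrictions of $\Pi\circ F$ to the two spheres into which $\overline\Sigma$ cuts $\Sp^N$. So $[f]=[f_+]+[f_-]$, with a base point on the rim of $\Sigma$. By induction it suffices to show
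\begin{equation}\label{eq:subadd}
\E_1(f)\le\E_1(f_+)+\E_1(f_-).
\end{equation}

This is standard, cf.\ \cite{DK98}. Take almost minimizing Lipschitz maps $g_\pm$ homotopic to $f_\pm$. Precomposing with a map that collapses a small ball, we make each of them constant near a point, at arbitrarily small cost in energy. There is a Lipschitz path $\gamma$ in $\n$ such that the connected sum of $g_-$ and $g_+$ along $\gamma$ is homotopic to $f$. By conformal invariance we may work on $\R^N\cup\{\infty\}$, with $g_+$ constant outside $B(0,\rho)$ and $g_-$ constant on $B(0,1)$, where $\rho$ is arbitrarily small. The neck $x\mapsto\gamma(\log|x|/\log\rho)$ has energy at most $C\Lip(\gamma)^N|\log\rho|^{1-N}$. This tends to $0$ with $\rho$, and \eqref{eq:subadd} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:compare}]
Take $\eps_0=\delta/4$. Lemmas~\ref{la:extension} and \ref{la:linear} give $\E_1(f)\le C\G_\eps(f)$. If $C\G_\eps(f)<1$, then $P=\emptyset$ and $f$ is null-homotopic. For $\beta<1$, Chebyshev's inequality gives
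\begin{equation}\label{eq:cheb}
\G_\eps(g)\le\eps^{-N/\beta}[g]_{W^{\beta,N/\beta}}^{N/\beta},
\end{equation}
so $\E_1\le C_\beta\E_\beta$. The reverse inequality is Lemma~\ref{la:gap}.
\end{proof}

\section{Integral Estimates: Proof of Proposition~\ref{pr:upper}}\label{s:upper}

Fix rational bases of the spaces $Z^n_k$, and call their elements \emph{generators}. An element $z$ of degree $|z|=n$ and lower degree $k$ has \emph{weight}
\[
w(z):=n+k.
\]
Thus $D_0$ preserves the weight and $D-D_0$ lowers it. For a generator $z$, the element $Dz$ is a polynomial in generators of smaller lower degree.

A \emph{morphism} is a homomorphism of differential graded algebras. A \emph{homotopy} of morphisms into $\Omega(X)$ is a morphism into $\Omega(X\times I)$, where $I=[0,1]$.

We recall the classification of morphisms into $\Omega(\Sp^m)$, $m\ge2$; see \cite[Sections 12--15]{FHT01}. Let $\omega$ be the volume form of integral one. The inclusion $\R\oplus\R\omega\subset\Omega(\Sp^m)$ is a quasi-isomorphism. Hence every morphism $\phi:(\Lambda Z,D)\to\Omega(\Sp^m)$ is homotopic to one of the form
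\begin{equation}\label{eq:normal}
\phi_a(z)=a(z)\,\omega\ \text{ for }z\in Z^m,\qquad\phi_a(z)=0\ \text{ for all other generators},
\end{equation}
where $a$ is a linear form on $Z^m$ that vanishes on $D'Z^{m-1}$. The numbers
\[
\langle\phi,z\rangle:=a(z),\qquad z\in Z^m,\ D'z=0,
\]
are a complete set of homotopy invariants of $\phi$. They are additive under connected sums and change sign under reflections. The invariant represented by a cocycle $z\in Z^N$ is $f\mapsto\langle f^*\mu,z\rangle$. The same classification holds for $(\Lambda Z,D_0)$, whose differential has no linear part.

\begin{proof}[Proof of Proposition~\ref{pr:upper}]
Let $\phi=g^*\mu$ and $\lambda=1+\|Dg\|_{L^N}$. If $N=2$, then $L=0$ and $\deg(g)$ is the integral of the pullback of a $2$-form, so the claim is clear. Assume $N\ge3$.

On $n$-forms with $1\le n\le N-1$ put $d^{-1}=d^*\Delta^{-1}$. Then $\theta-dd^{-1}\theta$ is coexact. For $2\le n\le N-1$, the Calder\'on--Zygmund and Sobolev inequalities give
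\begin{equation}\label{eq:CZ}
\|d^{-1}\theta\|_{L^{N/(n-1)}}+\|dd^{-1}\theta\|_{L^{N/n}}\le C\|\theta\|_{L^{N/n}}.
\end{equation}
For a form $\sigma=\sigma_s+ds\wedge\tau_s$ on $\Sp^N\times I$ let $(\mathcal I\sigma)_s=\int_0^s\tau_u\,du$, so that $d\mathcal I\sigma+\mathcal Id\sigma=\sigma-\sigma_0$. By induction on the lower degree we define
\begin{align*}
\theta(z)&:=\phi(z)+(\mathcal I\Phi(Dz))_1,\\
\xi(z)&:=-d^{-1}\theta(z)\ \text{ if }|z|\le N-1,\qquad\xi(z):=0\ \text{ otherwise},\\
\Phi(z)&:=\phi(z)+\mathcal I\Phi(Dz)+d\big(s\,\xi(z)\big),
\end{align*}
and extend $\Phi$ multiplicatively. Then $d\Phi(z)=\Phi(Dz)$, so $\Phi$ is a homotopy starting at $\phi$. On generators it has the form $\Phi(z)=\phi_s(z)+ds\wedge\xi(z)$, and $\phi_1(z)=\theta(z)+d\xi(z)$.

For $|z|\le N-1$ the form $\phi_1(z)$ is coexact. We claim that it vanishes for $|z|\le N-2$. By induction on $|z|$, the decomposable part of $Dz$ is killed by $\phi_1$. So $d\phi_1(z)=\phi_1(D'z)$ is both exact and coexact, hence zero. Then $\phi_1(z)$ is closed and coexact, hence zero as well.

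Therefore $\phi_1$ takes values in the subalgebra $\R\oplus d^*\Omega^N\oplus\Omega^N$. In it all products of positive-degree elements vanish, and the harmonic projection is a multiplicative quasi-isomorphism onto $\R\oplus\R\omega$. It follows that
\begin{equation}\label{eq:formula}
\langle\phi,z\rangle=\int_{\Sp^N}\theta(z)\qquad\text{for }z\in Z^N\text{ with }D'z=0.
\end{equation}

Finally we show, by induction on the lower degree, that for generators with $|z|\le N$,
\[
\|\theta(z)\|_{L^{N/|z|}}+\sup_s\|\phi_s(z)\|_{L^{N/|z|}}+\|\xi(z)\|_{L^{N/(|z|-1)}}\le C\lambda^{w(z)}.
\]
We have $\|\phi(z)\|_{L^{N/|z|}}\le C\lambda^{|z|}$. The $ds$-component of $\Phi(Dz)$ is a combination of products
\[
\xi(y_1)\wedge\phi_s(y_2)\wedge\dots\wedge\phi_s(y_j),\qquad\sum|y_i|=|z|+1,\quad\sum w(y_i)\le w(z),
\]
and in the nonzero ones all $|y_i|\le N-1$. By H\"older's inequality each has $L^{N/|z|}$-norm at most $C\lambda^{w(z)}$. Together with \eqref{eq:CZ} this closes the induction. Now apply \eqref{eq:formula} to a cocycle in $Z^N_0\oplus\dots\oplus Z^N_L$ that represents $\deg$.
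\end{proof}

\section{Construction of Efficient Maps: Proof of Proposition~\ref{pr:lower}}\label{s:lower}

Let $\rho_p$ be the algebra endomorphism of $\Lambda Z$ given by $\rho_pz=p^{w(z)}z$. For $t>0$ put $D_t:=\rho_t^{-1}D\rho_t$. As $D-D_0$ lowers the weight, $D_tz$ is a polynomial in $t$ whose value at $t=0$ is $D_0z$. Write $\M_t:=(\Lambda Z,D_t)$. Then $\M_1$ is the filtered model of $\n$, and for $p>0$
\[
\rho_p:\M_{pt}\to\M_t\quad\text{is an isomorphism.}
\]
The algebra $\M_0$ is rational, minimal and simply connected, with finite-dimensional cohomology. So there is a formal, simply connected compact Riemannian manifold with boundary $Y_0$ that has a minimal model $\mu_0:\M_0\to\Omega(Y_0)$; it is a thickening of a finite complex.

The idea is as follows. A large homotopy class is described by a bounded morphism on $\M_t$ with $t$ very small. Globally such a morphism need not be close to one on $\M_0$, but on each contractible piece it is. We can therefore use the known results for the formal space $Y_0$ one cube at a time, pass to a finer grid and a larger $t$, and repeat. Refining scale by scale is an idea of \cite{BM22,BGM24}. The new point is its combination with the degeneration $\M_t\to\M_0$.

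From now on $\Omega(X)$ denotes Whitney's flat forms on a finite polyhedron or compact manifold $X$, with the comass norm $\|\cdot\|_\infty$; see \cite[Section 2]{BM22}. They compute real cohomology, pull back under Lipschitz maps, restrict to subpolyhedra and can be glued along them. For a fixed pair $(K,J)$, an exact form $\sigma$ of the relative complex $\Omega(K,J)$ has a relative primitive of norm at most $C\|\sigma\|_\infty$. For a morphism $\phi$ we define two sizes, with maxima over generators:
\[
\Dil(\phi):=\max_z\|\phi(z)\|_\infty^{1/|z|},\qquad\Wt(\phi):=\max_z\|\phi(z)\|_\infty^{1/w(z)}.
\]
Only the finitely many generators with $|z|\le\dim X$ matter. Note that $\Wt(\phi)\le\max\{1,\Dil(\phi)\}$ and $\Wt(\phi\rho_p)=p\Wt(\phi)$.

For $\lambda\ge3$ we write $\lambda^+$ for $\lambda(\log\lambda)^C$, where $C$ may change from line to line. In particular $C\lambda^+$ and $(\lambda^+)^+$ are again of the form $\lambda^+$, and $\lambda^+\le\lambda^C$.

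We use two published theorems. In both, $Y$ is a simply connected compact Riemannian manifold, possibly with boundary, with a minimal model $\mu_Y:\M_Y\to\Omega(Y)$, and $X$ is a finite simplicial complex. The constants depend on these data. The first is Manin's shadowing principle \cite[Theorem 4-1]{M19}, in its version for flat forms \cite[Section 6]{BM22}, \cite[Section 4]{BGM24}.

\begin{theorem}[Manin]\label{th:shadow}
Let $\phi:\M_Y\to\Omega(X)$ be homotopic to $f^*\mu_Y$ for some $f:X\to Y$, and let $\Dil(\phi)\le\lambda$ with $\lambda\ge1$. Then $f$ is homotopic to a $C\lambda$-Lipschitz map $g$, and $\phi$ is homotopic to $g^*\mu_Y$ by a homotopy $\Phi$ with $\Dil(\Phi)\le C\lambda$.
\end{theorem}

The second is \cite[Theorem B and Theorem 3.1]{BGM24}.

\begin{theorem}[Berdnikov--Guth--Manin]\label{th:BGM}
Let $Y$ be formal.
\begin{enumerate}
\item[(a)] For $\lambda\ge3$, every null-homotopic $\lambda$-Lipschitz map $X\to Y$ has a $\lambda^+$-Lipschitz null-homotopy.
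\item[(b)] There are integers $q_0\ge1$ and $b\ge2$ such that for each $q=q_0b^j\ge3$ there is a $q^+$-Lipschitz map $r_q:Y\to Y$ that acts on $H^n(Y;\R)$ as multiplication by $q^n$, for all $n$.
\end{enumerate}
\end{theorem}

We begin with two lemmas on $\M_0$. In what follows $2\le m\le N$ and $Q=[0,1]^m$.

\begin{lemma}\label{la:sphere}
Let $\phi:\M_0\to\Omega(\Sp^m)$. Then $|\langle\phi,z\rangle|\le(C\Wt(\phi))^{w(z)}$ for all generators $z\in Z^m$. If all these numbers vanish, then $\phi$ extends to a morphism $\Phi:\M_0\to\Omega(B^{m+1})$ on the closed ball, with $\Wt(\Phi)\le C\Wt(\phi)$.
\end{lemma}

\begin{proof}
Each $\rho_p$ is an automorphism of $\M_0$, so we may assume that $\Wt(\phi)=1$. We construct $\Phi$ by induction on the degree, which is possible because $\M_0$ is minimal. Extend $\phi(z)$ to a form $\tilde\phi(z)$ on the ball by radial pullback and a cutoff. Then $\tilde\phi(z)$ and $d\tilde\phi(z)$ are bounded. The form $\Phi(D_0z)-d\tilde\phi(z)$ is closed and bounded, and it vanishes on $\Sp^m$. If it is exact in the relative complex, we obtain $\Phi(z)$ by adding a bounded relative primitive to $\tilde\phi(z)$. This is automatic unless $|z|=m$, in which case the obstruction is
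\[
\int_{\Sp^m}\phi(z)-\int_{B^{m+1}}\Phi(D_0z).
\]
This number is bounded, and it remains to see that it equals $\langle\phi,z\rangle$.

It does not depend on the extension $\Phi$ chosen on $\Lambda Z^{<m}$. Indeed, two extensions glue to a morphism $\Lambda Z^{<m}\to\Omega(\Sp^{m+1})$, which is null-homotopic. So we may use a homotopy from $\phi$ to $\phi_a$ on a collar, and zero inside. Stokes' theorem then gives the value $a(z)$.
\end{proof}

A morphism on $Q$ that vanishes on $\partial Q$ is regarded as a morphism on $\Sp^m\supset Q$, extended by zero.

\begin{lemma}\label{la:realize}
Let $\lambda\ge3$, and let $a$ be a linear form on $Z^m$ with $|a(z)|\le\lambda^{w(z)}$ on generators. Then there is $\psi:\M_0\to\Omega(Q)$, vanishing on $\partial Q$, with $\langle\psi,\cdot\rangle=a$ and $\Dil(\psi)\le\lambda^+$.
\end{lemma}

\begin{proof}
For each generator $z\in Z^m$ fix a Lipschitz map $f_z:Q\to Y_0$, constant on $\partial Q$, such that $\langle f_z^*\mu_0,\cdot\rangle$ is at least $1$ on $z$ and vanishes on the other generators. This is possible because the generators are rational.

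Take $r_q$ from Theorem~\ref{th:BGM}(b) with $\lambda\le q\le C\lambda$. The quasi-isomorphisms $r_q^*\mu_0\rho_q^{-1}$ and $\mu_0$ induce the same map in cohomology. By the uniqueness of the filtered model \cite[Theorem 4.4]{HS79}, $r_q^*\mu_0$ is therefore homotopic to $\mu_0u\rho_q$, where $u$ is an automorphism of $\M_0$ such that $u-\mathrm{id}$ strictly decreases the lower degree. Hence $\psi_z:=(r_q\circ f_z)^*\mu_0$ satisfies $\Dil(\psi_z)\le\lambda^+$ and
\[
\langle\psi_z,z\rangle\ge\lambda^{w(z)},\qquad\langle\psi_z,y\rangle=0\quad\text{for generators }y\ne z\text{ with }w(y)\le w(z).
\]
Precompose $\psi_z$ with a suitable $\rho_s$, $s\in[0,1]$, and reflect $Q$ if necessary. This does not increase the dilatation, and it achieves $\langle\psi_z,z\rangle=a(z)$. By Lemma~\ref{la:sphere}, $|\langle\psi_z,y\rangle|\le(\lambda^+)^{w(y)}$ for all generators $y$.

Now run through the generators of $Z^m$ in order of increasing weight. At each step construct $\psi_z$ as above, and replace $a$ by $a-\langle\psi_z,\cdot\rangle$ and $\lambda$ by $\lambda^+$. The values of $a$ that were already made zero stay zero. In the end, place the finitely many morphisms $\psi_z$ in disjoint subcubes of $Q$.
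\end{proof}

If $\n$ is formal we may take $D=D_0$. Then Lemma~\ref{la:realize} and Theorem~\ref{th:shadow} already give $\Lip(\alpha)\le\|\alpha\|^+$. For the general case we need to change the parameter $t$.

\begin{lemma}\label{la:perturb}
Let $J\subset K$ be finite polyhedra such that $K$ has a Lipschitz strong deformation retraction onto $J$. There is $A=A(K,J)$ with the following property. Let $s,t\in[0,1]$ and $R\ge3$. Let $\Phi_0:\M_s\to\Omega(K)$ and $\phi:\M_t\to\Omega(J)$ satisfy
\[
\Wt(\Phi_0)\le R,\qquad\eta:=|s-t|+\max_z\big\|\phi(z)-\Phi_0(z)|_J\big\|_\infty\le R^{-A}.
\]
Then $\phi$ extends to $\Phi:\M_t\to\Omega(K)$ with $\|\Phi(z)-\Phi_0(z)\|_\infty\le R^A\eta$ for all generators $z$.
\end{lemma}

\begin{proof}
Let $\pi:K\to J$ be the retraction. Integration along the deformation gives an operator $T$, bounded in $\|\cdot\|_\infty$, with
\[
dT\sigma+Td\sigma=\sigma-\pi^*(\sigma|_J),\qquad(T\sigma)|_J=0.
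\]
By induction on the lower degree, set $\sigma_z:=\Phi(D_tz)-\Phi_0(D_sz)$ and
\[
\Phi(z):=\Phi_0(z)+\pi^*\big(\phi(z)-\Phi_0(z)|_J\big)+T\sigma_z.
\]
Then $\Phi(z)|_J=\phi(z)$. The form $\sigma_z$ is closed and $\sigma_z|_J=d(\phi(z)-\Phi_0(z)|_J)$. Hence $d\Phi(z)=\Phi_0(D_sz)+\sigma_z=\Phi(D_tz)$.

Suppose that $\|\Phi(y)-\Phi_0(y)\|_\infty\le R^{A'}\eta\le1$ for the generators $y$ treated earlier. Since $D_tz$ is a fixed polynomial in $t$ and in those generators, $\|\sigma_z\|_\infty\le R^{A'+C}\eta$. Only finitely many generators have degree at most $\dim K$, so the estimate follows with a large enough $A$.
\end{proof}

The next lemma is the key step. Let $J_Q:=(Q\times\{0\})\cup(\partial Q\times I)$.

\begin{lemma}\label{la:cube}
There is $A$ such that the following holds for $\lambda\ge3$ and $0\le t\le\lambda^{-A}$. Let $\chi:\M_t\to\Omega(J_Q)$ satisfy
\[
\Wt(\chi)\le\lambda,\qquad\Dil(\chi|_{\partial Q\times\{1\}})\le\lambda.
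\]
Then $\chi$ extends to $\Phi:\M_t\to\Omega(Q\times I)$ with
\[
\Wt(\Phi)\le\lambda^+,\qquad\Dil(\Phi|_{Q\times\{1\}})\le\lambda^+.
\]
\end{lemma}

\begin{proof}
\underline{Case 1: $t=0$.} Since $J_Q$ is contractible, $\chi|_{\partial Q\times\{1\}}$ is homotopic to the pullback of $\mu_0$ by a constant map. By Theorem~\ref{th:shadow} it is homotopic, with dilatation at most $C\lambda$, to $g^*\mu_0$ for a null-homotopic $C\lambda$-Lipschitz map $g:\partial Q\to Y_0$. By Theorem~\ref{th:BGM}(a), $g$ has a $\lambda^+$-Lipschitz null-homotopy. Place the algebraic homotopy, followed by the pullback of $\mu_0$ under this null-homotopy, on a collar of $\partial Q$. This extends $\chi$ over the top face $Q\times\{1\}$ with dilatation at most $\lambda^+$, and the extension vanishes on a fixed inner cube $Q'$.

We now have a morphism $\chi'$ on the $m$-sphere $\partial(Q\times I)$ with $\Wt(\chi')\le\lambda^+$. By Lemma~\ref{la:sphere}, $|\langle\chi',z\rangle|\le(\lambda^+)^{w(z)}$. Lemma~\ref{la:realize} provides a morphism on $Q'$ that vanishes on $\partial Q'$, has the opposite invariants, and has dilatation at most $\lambda^+$. After inserting it, all invariants vanish. Lemma~\ref{la:sphere} then gives the extension to $Q\times I$.

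\underline{Case 2: $t>0$.} Apply Lemma~\ref{la:perturb} to the pair $(J_Q,\text{point})$, with $\chi$ in the role of $\Phi_0$. If $A$ is large, we obtain $\chi_0:\M_0\to\Omega(J_Q)$ with
\[
\|\chi_0(z)-\chi(z)\|_\infty\le\lambda^Ct\le1.
\]
So $\chi_0$ satisfies the hypotheses with $2\lambda$ in place of $\lambda$. By Case 1 it has an extension $\Phi_0$ with the required bounds.

Apply Lemma~\ref{la:perturb} again, now to the pair $(Q\times I,J_Q)$ and the morphisms $\Phi_0$ and $\chi$. Here $R=\lambda^+\le\lambda^C$ and $\eta\le\lambda^Ct$, with constants that do not depend on $A$. If $A$ is large, we obtain an extension $\Phi$ of $\chi$ with $\|\Phi(z)-\Phi_0(z)\|_\infty\le1$. It satisfies the same bounds as $\Phi_0$, up to a factor of $2$.
\end{proof}

\begin{lemma}\label{la:step}
There is $B\ge2$ with the following property. Let $X$ be a finite complex of unit cubes of dimension at most $N$. Let $p\ge3$, $0<t\le p^{-B}$, and let $\phi:\M_t\to\Omega(X)$ satisfy $\Dil(\phi)\le1$. Then $\phi\rho_p:\M_{pt}\to\Omega(X)$ is homotopic to a morphism of dilatation at most $p^+$. The constants do not depend on $X$.
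\end{lemma}

\begin{proof}
We have $\Wt(\phi\rho_p)\le p=:\lambda_1$. By induction on $m$ we construct a homotopy $\Phi$ on $X^{(m)}\times I$, starting at $\phi\rho_p$, such that
\[
\Wt(\Phi)\le\lambda_m,\qquad\Dil(\Phi|_{X^{(m)}\times\{1\}})\le\lambda_m,\qquad\lambda_m:=\lambda_{m-1}^+.
\]
On $X^{(1)}\times I$ we send all generators to zero, which is consistent because they have degree at least $2$. For an $m$-cube $Q$, the morphism $\phi\rho_p$ and the homotopy already constructed define a morphism on $J_Q$. We extend it by Lemma~\ref{la:cube} with $\lambda=\lambda_{m-1}$. This requires $pt\le\lambda_{m-1}^{-A}$, which holds for large $B$ because $\lambda_N=p^+\le p^C$. The extensions agree on common faces, so they glue.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
Choose a linear projection $\varpi$ of $Z^N$ onto its subspace of $D'$-cocycles that preserves each space $Z^N_0\oplus\dots\oplus Z^N_k$. Take $f\in\alpha$ and set $a(z):=\langle f^*\mu,\varpi z\rangle$. Then $a$ vanishes on $D'Z^{N-1}$, and the morphism $\phi_a$ of \eqref{eq:normal} is homotopic to $f^*\mu$. For a generator $z\in Z^N_k$, the invariant represented by $\varpi z$ is a combination of the $\deg_i$ with $L_i\le k$. Hence $|a(z)|\le C\|\alpha\|^{N+k}$.

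Identify $\Sp^N$ with $X_0=\partial[0,1]^{N+1}$ by a bi-Lipschitz map. Then $\Wt(\phi_a)\le\lambda:=C\|\alpha\|$, with $C\ge1$. Put $t_0=1/\lambda$ and $\phi_0=\phi_a\rho_{t_0}$, so that $\phi_0:\M_{t_0}\to\Omega(X_0)$ has $\Dil(\phi_0)\le1$.

Suppose that $\phi_j:\M_{t_j}\to\Omega(X_j)$ has $\Dil(\phi_j)\le1$, and that $p_j:=t_j^{-1/B}\ge3$. Put $t_{j+1}=p_jt_j$. By Lemma~\ref{la:step}, $\phi_j\rho_{p_j}$ is homotopic to a morphism $\phi_{j+1}$ on $\M_{t_{j+1}}$ whose dilatation is at most an integer $q_j\le p_j^+$. Subdivide the cubes of $X_j$ into cubes of side $1/q_j$ and rescale by the factor $q_j$. On the resulting complex $X_{j+1}$ of unit cubes we again have $\Dil(\phi_{j+1})\le1$.

Since $\log(1/t_j)=(1-1/B)^j\log\lambda$, the process stops after $n\le C\log\log\lambda$ steps, with $3^{-B}<t_n\le1$. The morphism $\psi:=\phi_n\rho_{1/t_n}$ is defined on $\M_1$ and has bounded dilatation on $X_n$. It is homotopic to $\phi_a$, because $t_0p_0\cdots p_{n-1}=t_n$. In the metric of $X_0$,
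\[
\Dil(\psi)\le C\prod_{j<n}q_j\le C(\log\lambda)^{Cn}\prod_{j<n}p_j\le\lambda\,e^{C(\log\log\lambda)^2}.
\]

Finally, let $\iota:\M_\n\to\M_1$ be a fixed minimal model of $\M_1$. Then $\mu\iota$ is a minimal model of $\n$, the morphism $\psi\iota$ is homotopic to $f^*\mu\iota$, and $\Dil(\psi\iota)\le C\Dil(\psi)$. Theorem~\ref{th:shadow}, applied with $Y=\n$, gives the required representative of $\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:main}

Mollifying a Lipschitz map and projecting back to $\n$ preserves its homotopy class, increases its Lipschitz constant by at most a constant factor, and approximates it in $W^{1,N}$. So we may pass freely between Lipschitz and smooth representatives.

\begin{proof}[Proof of Theorem~\ref{th:main}]
(i) We may assume that $f$ is not null-homotopic. By Proposition~\ref{pr:compare}, every map $g$ in its class has $\G_{\eps_0}(g)\ge c$. By Lemma~\ref{la:gap} this gives $\E_1(f)\ge c$. Propositions~\ref{pr:upper} and \ref{pr:compare} now yield
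\begin{equation}\label{eq:E1}
|\deg(f)|\le C\,\E_1(f)^{\frac{N+L}N}\le C\,\G_\eps(f)^{\frac{N+L}N}.
\end{equation}
The first inequality is \eqref{eq:main} for $\beta=1$. For $\beta<1$ use \eqref{eq:cheb} with $\eps=\eps_0$.

(ii) We may choose the basis in the definition of $\|\cdot\|$ so that $\deg_1=\deg$. The image of $\pi_N(\n)$ under $(\deg_1,\dots,\deg_r)$ is a full lattice in $\R^r$. So there is a class $\alpha$ whose image lies at bounded distance from $(\lambda^{N+L},0,\dots,0)$. For large $\lambda$ we have $|\deg(\alpha)|\ge\frac12\lambda^{N+L}$ and $\|\alpha\|\le2\lambda$, and Proposition~\ref{pr:lower} provides $f_\lambda$.

By Lemma~\ref{la:gap}, both $\G_\eps(f_\lambda)$ and $[f_\lambda]_{W^{\beta,N/\beta}}^{N/\beta}$ are at most $\lambda^{N+o(1)}$. Hence the exponents in (i) cannot be lowered.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:size}]
The first inequality follows from \eqref{eq:E1}, applied to each $\deg_i$, together with $\E_1(\alpha)\ge c$ and Proposition~\ref{pr:compare}. The second follows from Lemma~\ref{la:gap}, and the third is Proposition~\ref{pr:lower}. The group $\pi_N(\n)$ is finitely generated, so the number of classes with $\|\alpha\|\le\lambda$ is comparable to $\lambda^{\sum_i(N+L_i)}$. Finally, if $\alpha$ has infinite order, then $\|n\alpha\|$ is comparable to $n^{1/(N+L(\alpha))}$ for large $n$.
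\end{proof}

\section{Examples and comparison with earlier results}\label{s:examples}

\begin{example}
For $\n=\Sp^{2n}$ the generators are $x\in Z_0^{2n}$ and $y\in Z_1^{4n-1}$, with $Dy=x^2$. So the Hopf degree has $L=1$, and
\[
|\deg_H(f)|\le C\,[f]_{W^{\beta,\frac{4n-1}\beta}}^{\frac{4n}\beta}\quad\text{for all }\beta\in(0,1],\qquad|\deg_H(f)|\le C\,\G_\eps(f)^{\frac{4n}{4n-1}}.
\]
The first estimate was proved in \cite{SVS20} for $\beta\ge1-\frac1{4n}$. The two estimates answer the question on the Hopf degree in \cite{VS20}.
\end{example}

\begin{example}
For $\n=\mathbb{CP}^n$ and $N=2n+1$ we have $Dy=x^{n+1}$, so again $L=1$. The optimal exponent is $(2n+2)/\beta$ for every $\beta$. For $n=2$ the estimate in \cite{PS22} required $\beta\ge\frac78$.
\end{example}

\begin{example}
For $\n=(\Sp^2\times\Sp^2)\#\mathbb{CP}^2$ the cohomology is generated in degree $2$, so $Z^4=Z^4_2$. Every nonzero invariant of $\pi_4(\n)$ therefore has the optimal exponent $6/\beta$ for every $\beta$. The estimate in \cite{PS22} required $\beta\ge\frac34$.
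\end{example}

\begin{example}
Suppose that the rational Hurewicz map is not injective on $\pi_N(\n)\otimes\mathbb Q$. Then some $\deg$ has $L\ge1$, and Theorem~\ref{th:main}(ii) gives classes $\alpha_j$ with $\deg(\alpha_j)\to\infty$ and $\E_\beta(\alpha_j)/\deg(\alpha_j)\to0$. This is the hypothesis of the main theorem of \cite{DGM25}. It follows that, for every $\beta\in(0,1]$, infinitely many classes in $\pi_N(\n)$ contain a minimizer of the $W^{\beta,N/\beta}$-energy.
\end{example}

We end by showing that \eqref{eq:main} need not be attained up to a constant. The target is modelled on the Lipschitz counterexample of \cite[Theorem C]{BM22}. For Sobolev energies one must also deal with concentration.

\begin{proposition}\label{pr:loss}
There are a simply connected $\n$ and an invariant $\deg:\pi_5(\n)\to\R$ with $L(\deg)=1$ such that, for every $\beta\in(0,1]$,
\[
\sup\{|\deg(\alpha)|:\E_\beta(\alpha)\le\lambda^5\}=o(\lambda^6)\qquad\text{as }\lambda\to\infty.
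\]
\end{proposition}

\begin{proof}
Let $X$ be the connected sum of $11$ copies of $\mathbb{CP}^2$, and let $Y$ be $X\times\Sp^2$ with an open ball removed. Represent the standard generators of $H^2(X)$, $H^4(X)$ and $H^2(\Sp^2)$ by closed forms $x_1,\dots,x_{11}$, $b$ and $a$ on $X\times\Sp^2$ that vanish near the ball. On $Y$ there are forms $\eta$ and $\gamma_{ik}$ with
\[
a\wedge b=d\eta,\qquad x_i\wedge x_k-\delta_{ik}b=d\gamma_{ik}.
\]
Let $\n$ be the boundary of a smooth regular neighbourhood of $Y$ in a Euclidean space of high dimension. There is a smooth map $\n\to Y$ that induces isomorphisms on $\pi_j$ for $j\le6$, and we pull all forms back to $\n$. By Stokes' theorem,
\[
\deg(f):=\int_{\Sp^5}f^*a\wedge d^{-1}f^*b-f^*\eta
\]
is a rational homotopy invariant. It equals $\pm1$ on the class of $\partial Y$, whose Hurewicz image is zero. So $L\ge1$. By \eqref{eq:CZ}, $|\deg(f)|\le C(1+\|Df\|_{L^5})^6$, so $L=1$ by Theorem~\ref{th:main}(ii).

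By Proposition~\ref{pr:compare} it suffices to treat $\beta=1$. Suppose that the claim fails. After stereographic projection, there are smooth maps $g_j:\R^5\to\n$, constant near infinity, and numbers $\lambda_j\to\infty$ with
\[
\|Dg_j\|_{L^5}\le2\lambda_j,\qquad|\deg(g_j)|\ge c\lambda_j^6.
\]
Any primitive of $g_j^*b$ may be used to compute $\deg(g_j)$, so we let $d^{-1}=d^*\Delta^{-1}$ be the Euclidean operator. The forms $b_j:=\lambda_j^{-4}g_j^*b$ are bounded in $L^{5/4}$. By H\"older's inequality, $\|d^{-1}b_j\|_{L^{5/3}}\ge c$ for large $j$.

We use the refined Sobolev inequality of \cite{GMO97}. Put $S_j=\sup_{\tau>0}\tau^2\|e^{-\tau\Delta}b_j\|_\infty$, and let $\mathsf M$ be the maximal function. Then
\[
|d^{-1}b_j|\le C\int_0^\infty\tau^{-1/2}\min\{\mathsf Mb_j,\tau^{-2}S_j\}\,d\tau\le C(\mathsf Mb_j)^{3/4}S_j^{1/4}.
\]
Hence $S_j\ge c$. After translating and dilating the $g_j$, which preserves $\|Dg_j\|_{L^5}$, we may assume that $|e^{-\Delta}b_j(0)|\ge c$.

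Along a subsequence, $b_j\rightharpoonup b_\infty\ne0$ in $L^{5/4}$ and $\lambda_j^{-2}g_j^*x_i\rightharpoonup\xi_i$ in $L^{5/2}$. Moreover $\lambda_j^{-4}g_j^*\gamma_{ik}\to0$ in $L^{5/3}$. Wedge products of closed forms bounded in $L^{5/2}$ pass to weak limits, because their local primitives converge strongly. Therefore
\[
\xi_i\wedge\xi_k=\delta_{ik}\,b_\infty\qquad\text{almost everywhere.}
\]
At a point where this holds and $b_\infty\ne0$, the eleven $2$-forms $\xi_i$ are linearly independent. This is impossible, since $\dim\Lambda^2\R^5=10$.
\end{proof}

\appendix
\section{From $W^{1,N}$ to gap potentials}

The following estimates are known; the first is due to Nguyen \cite{N06}. We include the short proof.

\begin{lemma}\label{la:gap}
Let $g\in\Lip(\Sp^N,\n)$, $\eps>0$ and $\beta\in(0,1)$. Then
\[
\G_\eps(g)\le C\eps^{-N}\int_{\Sp^N}|Dg|^N,\qquad[g]_{W^{\beta,N/\beta}}^{N/\beta}\le C_\beta\int_{\Sp^N}|Dg|^N.
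\]
\end{lemma}

\begin{proof}
Let $u$ be the maximal function of $|Dg|$, so that $|g(x)-g(y)|\le C|x-y|(u(x)+u(y))$. By symmetry,
\[
\G_\eps(g)\le2\int_{\Sp^N}\int_{|x-y|>\frac{\eps}{2Cu(x)}}\frac{dy}{|x-y|^{2N}}\,dx\le C\eps^{-N}\int_{\Sp^N}u^N.
\]
Since $N\ge2$, the maximal theorem gives the first estimate. For $p=N/\beta$ we have
\[
[g]_{W^{\beta,p}}^p=p\int_0^{\operatorname{diam}\n}\eps^{p-1}\G_\eps(g)\,d\eps,
\]
and the second estimate follows because $p>N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM24} A.~Berdnikov, L.~Guth, and F.~Manin. Degrees of maps and multiscale geometry. \emph{Forum Math. Pi}, 12:e2, 2024. arXiv:2207.12347.

\bibitem{BM22} A.~Berdnikov and F.~Manin. Scalable spaces. \emph{Invent. Math.}, 229:1055--1100, 2022. arXiv:1912.00590.

\bibitem{BBM05} J.~Bourgain, H.~Brezis, and P.~Mironescu. Lifting, degree, and distributional Jacobian revisited. \emph{Comm. Pure Appl. Math.}, 58:529--551, 2005.

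\bibitem{BBN05} J.~Bourgain, H.~Brezis, and H.-M.~Nguyen. A new estimate for the topological degree. \emph{C. R. Math. Acad. Sci. Paris}, 340:787--791, 2005.

\bibitem{BN95} H.~Brezis and L.~Nirenberg. Degree theory and BMO. I. Compact manifolds without boundaries. \emph{Selecta Math. (N.S.)}, 1:197--263, 1995.

\bibitem{DGM25} A.~Detaille, A.~Grzela, and K.~Mazowiecka. Existence of minimizing $n$-harmonic maps in homotopy classes by critical exponents. arXiv:2506.05060.

\bibitem{DK98} F.~Duzaar and E.~Kuwert. Minimization of conformally invariant energies in homotopy classes. \emph{Calc. Var. Partial Differential Equations}, 6:285--313, 1998.

\bibitem{E20} R.~Elliott. Iterated integrals in quantitative topology. arXiv:2012.08937.

\bibitem{FHT01} Y.~F\'elix, S.~Halperin, and J.-C.~Thomas. \emph{Rational homotopy theory}. Graduate Texts in Mathematics 205. Springer, 2001.

\bibitem{GMO97} P.~G\'erard, Y.~Meyer, and F.~Oru. In\'egalit\'es de Sobolev pr\'ecis\'ees. \emph{S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles 1996--1997}, Exp. IV. \'Ecole Polytechnique, 1997.

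\bibitem{Gromov99} M.~Gromov. Quantitative homotopy theory. In \emph{Prospects in mathematics}, pages 45--49. Amer. Math. Soc., 1999.

\bibitem{HS79} S.~Halperin and J.~Stasheff. Obstructions to homotopy equivalences. \emph{Adv. Math.}, 32:233--279, 1979.

\bibitem{HR08} R.~Hardt and T.~Rivi\`ere. Connecting rational homotopy type singularities. \emph{Acta Math.}, 200:15--83, 2008.

\bibitem{M19} F.~Manin. Plato's cave and differential forms. \emph{Geom. Topol.}, 23:3141--3202, 2019.

\bibitem{N06} H.-M.~Nguyen. Some new characterizations of Sobolev spaces. \emph{J. Funct. Anal.}, 237:689--720, 2006.

\bibitem{PS22} W.~Park and A.~Schikorra. Quantitative estimates for fractional Sobolev mappings in rational homotopy groups. arXiv preprint, 2022.

\bibitem{R98} T.~Rivi\`ere. Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$. \emph{Comm. Anal. Geom.}, 6:427--483, 1998.

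\bibitem{SVS20} A.~Schikorra and J.~Van Schaftingen. An estimate of the Hopf degree of fractional Sobolev mappings. \emph{Proc. Amer. Math. Soc.}, 148:2877--2891, 2020.

\bibitem{S77} D.~Sullivan. Infinitesimal computations in topology. \emph{Inst. Hautes \'Etudes Sci. Publ. Math.}, 47:269--331, 1977.

\bibitem{VS20} J.~Van Schaftingen. Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps. \emph{Adv. Nonlinear Anal.}, 9:1214--1250, 2020.

\end{thebibliography}

\end{document}
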